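# Affine Springer fibers and Stokes data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a complex semisimple group and $\psi_1$ a generic element of a Cartan subalgebra. For every $d$, we identify the category of all microsheaves on the affine Springer fiber of $t^{d-1}\psi_1$ in the affine Grassmannian with quasi-coherent sheaves on a moduli stack of Stokes data for the dual group. The equivalence is t-exact and compatible with Hecke operators. It is a Betti geometric Langlands equivalence for $\mathbb P^1$ with an irregular singularity of arbitrary order. The proof uses neither opers nor the unramified geometric Langlands correspondence.

## 1. Introduction

The result of this paper belongs to two subjects: geometric Langlands duality with wild ramification, and mirror symmetry for Hitchin systems.

Bezrukavnikov, Boixeda Alvarez, McBreen and Yun [BBMY1] realize a homogeneous affine Springer fiber as a conical Lagrangian in a moduli space of irregular Higgs bundles on $\mathbb P^1$. They conjecture that microsheaves on it embed into ind-coherent sheaves on a stack of Stokes data for the dual group [BBMY1, Conjecture 1.4.1]. In [BBMY2] they study slope one. They first treat the case without level structure at $0$, where the Lagrangian is a discrete set. The affine Hecke category then describes a subcategory in the Iwahori case, which corresponds to a formal neighborhood on the spectral side.

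In higher slope, even without level structure at $0$, the Lagrangian is singular and of positive dimension, and almost all Langlands parameters are irreducible. We settle this case for every integer slope and generic leading term. We obtain an equivalence of the entire categories.

### 1.1. Microsheaves and Stokes data

**1.1.1. Affine Springer fiber.** Let $G$ be semisimple over $\mathbb C$, with maximal torus $T$, cocharacter lattice $\mathbb X$ and dual group $G^\vee$. The Killing form identifies $\mathfrak t$ with $\mathfrak t^*$. We call $\psi_1\in\mathfrak t$ *generic* if it separates the weights of the sum $\mathbb V$ of the fundamental representations of $\mathfrak g^\vee$. This excludes finitely many hyperplanes.

Fix a generic $\psi_1$ and $d\ge1$, and put $\gamma=t^{d-1}\psi_1$. The affine Springer fiber
$$\mathrm{Gr}_\gamma=\{g\in G(\!(t)\!)/G[\![t]\!] : \mathrm{Ad}(g^{-1})\gamma\in\mathfrak g[\![t]\!]\}$$
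is homeomorphic to a conical Lagrangian $\Lambda$ in a symplectic manifold $\mathcal M$. Its irreducible components $C_\nu$ are indexed by $\nu\in\mathbb X$.

**1.1.2. Stokes data.** Let $Y$ be the stack of tuples $(B^\vee_j)_{j\in\mathbb Z/2d}$ of Borel subgroups of $G^\vee$, with consecutive members opposite, modulo conjugation. It classifies Stokes data of $G^\vee$-connections on $\mathbb A^1$ with irregular part $\gamma\,dt$ at infinity [Bo]. We have $Y=\operatorname{Spec}R/T^\vee$ for an $\mathbb X$-graded ring $R$. Each $V\in\mathrm{Rep}(G^\vee)$ gives a universal Stokes sheaf $\sigma_V$ (see §5.1).

**1.1.3. Theorem** (see §7.3). *There is an equivalence*
$$\Phi:\mu\mathrm{Sh}_\Lambda(\mathcal M)\xrightarrow{\ \sim\ }\mathrm{QCoh}(Y)$$
*with the following properties.*

1. *It takes the perverse t-structure to the standard one. The microstalk of $\mathcal F$ along $C_\nu$ is the degree $\nu$ part of the graded $R$-module $\Phi(\mathcal F)$.*
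2. *It takes the Hecke operator $H_V$, at a moving point of $\mathbb A^1\setminus\{0\}$, to tensoring with $\sigma_V$.*

Hecke operators act on microsheaves through the next statement.

**1.1.4. Theorem** (see Theorem 3.2.1). *Microlocalization identifies $\mu\mathrm{Sh}(\mathcal M)$ with the category of rotation-equivariant Whittaker sheaves, in Tamarkin's model, on a stack of $G$-bundles with level structure at infinity.*

### 1.2. Applications

Let $y_0\in Y$ be the point with trivial Stokes matrices.

**1.2.1. Corollary** (see §7.3).

1. *Every point of $Y$ is the eigenvalue of a perverse Hecke eigensheaf with one-dimensional microstalk along every component of $\mathrm{Gr}_\gamma$. The fiber of $\mu\mathrm{Sh}_\Lambda(\mathcal M)$ at that point is the category of complexes of vector spaces.*
2. *The compact objects of $\mu\mathrm{Sh}_\Lambda(\mathcal M)$ form $D^b\mathrm{Coh}(Y)$.*
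3. *Microsheaves supported on finitely many components, with finite-dimensional microstalks, form $D^b\mathrm{Coh}_{y_0}(Y)$. Each $C_\nu$ supports a unique simple perverse microsheaf, which has rank one.*

Part (2) is homological mirror symmetry for $\mathcal M$, with the wrapped Fukaya category defined by microsheaves on the core, as proposed in [BBMY2, §4.8].

### 1.3. Relation to earlier work

For $d=1$, Theorem 1.1.3 is essentially [BBMY2, §§6.4–6.5]. For $\mathrm{SL}_2$ and $d=2$, the Lagrangian is a chain of projective lines, and microsheaves on such curves are described in [BK].

Jin and Yun [JY] prove mirror symmetry for affine Toda systems, which have the mildest wild ramification at two points. Hu and Shende [HS] prove mirror symmetry for a class of cluster varieties, with applications to braid varieties. Their A-side is the Fukaya category of a Betti space. To our knowledge it has not been identified with microsheaves on an affine Springer fiber.

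As in the proof of the unramified conjecture [GR], we show that the endomorphisms of a Whittaker object form a vector bundle on $Y$, and then compute its rank. Several other ideas are borrowed:

- The spectral action is modeled on [NY], with Stokes structures encoded by an extra real variable as in [DK].
- The Whittaker functional is a microstalk, as in [NT].
- Our averaging functors generalize those of [FGV], and replace Beilinson's projector [AGKRRV]. Deducing vanishing from exactness and an Euler characteristic is the strategy of [Ga].
- Theorem 4.1.1 uses the torus localization of Evens and Mirković [EM].

The new ingredients are a singular support estimate over symmetric powers of the curve (§4), a finiteness argument using a determinant (§6), and a proof of multiplicity one by the index theorem (§7).

### 1.4. Further directions

We do not prove the Iwahori form of the conjecture of [BBMY1], and we do not treat fractional slopes. We expect Theorem 1.1.3 to hold for all regular $\psi_1$. The main use of genericity is in §6.3.

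### 1.5. Notation and convention

Coefficients lie in an algebraically closed field $\Bbbk$ of characteristic zero. Categories are dg categories and functors are derived. Sheaves are not assumed constructible.

We assume $d\ge2$ and $G$ adjoint. For another isogeny type, both sides of Theorem 1.1.3 are the direct summands given by the sublattice of cocharacters of that group.

We write $X=\mathbb A^1$, $X^\circ=X\setminus\{0\}$, $\delta=(d-1)\dim G/B$, and
$$h_\mu(x)=\operatorname{Re}\big((\mu,\psi_1)x^d/d\big)\qquad(\mu\in\mathbb X).$$
The *eigenvalues of $\varphi\in\mathfrak g$ on* $V\in\mathrm{Rep}(G^\vee)$ are the numbers $(\mu,\varphi')$. Here $\mu$ runs over the weights of $V$, and $\varphi'\in\mathfrak t$ has the same invariants as $\varphi$. Products over weights are taken with multiplicity.

## 2. Affine Springer fiber and Hitchin moduli space

We recall the space $\mathcal M$, and construct a function that measures position in the noncompact directions of the Hitchin fibers.

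### 2.1. The moduli space

Let $\mathcal O_\infty=\mathbb C[\![t^{-1}]\!]$, with fraction field $F_\infty$. Let $\mathsf{Gr}=G(F_\infty)/G[t]$ be the thick Grassmannian. We pair elements of $\mathfrak g(F_\infty)$ by the coefficient of $t^{-1}$ in the Killing form. A covector at $g\in\mathsf{Gr}$ is then an element $\varphi$ of $\mathsf L_g=\mathrm{Ad}(g)\mathfrak g[t]$. We write $\varphi(x)$ for the value of $\mathrm{Ad}(g^{-1})\varphi$ at $x\in X$, which is defined up to conjugacy.

Choose a Borel subgroup $B=TU$. Let $\mathbf K$ be the pro-unipotent group with Lie algebra
$$\mathfrak k=t^{-1}\mathfrak b(\mathcal O_\infty)+t^{-d}\mathfrak g(\mathcal O_\infty),\qquad\text{so that}\qquad \mathfrak k^\perp=t^{-1}\mathfrak g(\mathcal O_\infty)+t^{d-2}\mathfrak u(\mathcal O_\infty).$$
Pairing with $\gamma$ defines a character $\psi:\mathbf K\to\mathbb G_a$. Put $\mathrm{Bun}=\mathbf K\backslash\mathsf{Gr}$, and let $\mathcal M$ be the Hamiltonian reduction of $T^*\mathsf{Gr}$ at $\psi$.

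Each element of $\gamma+\mathfrak k^\perp$ is $\mathbf K$-conjugate to a unique element of $\gamma+t^{-1}\mathfrak t(\mathcal O_\infty)$. The latter has stabilizer $T^1=\ker(T(\mathcal O_\infty)\to T)$. Hence
$$\mathcal M=T^1\backslash\{(g,\varphi):\varphi\in\mathsf L_g\cap(\gamma+t^{-1}\mathfrak t(\mathcal O_\infty))\}.\tag{2.1}$$

This is the space of [BBMY1, §2] for $t^d\psi_1$, with the level structure at $0$ removed as in [BBMY2, §4.6]. It is smooth and symplectic of dimension $2\delta$. The Hitchin map $(g,\varphi)\mapsto\varphi$ takes values in an affine space $\mathfrak A$. Loop rotation, combined with scaling of $\varphi$, contracts $\mathfrak A$ to $\gamma$. The fiber $\Lambda$ over $\gamma$ is homeomorphic to $\mathrm{Gr}_\gamma$.

The space $\mathcal M$ is separated. Indeed, suppose that two families over a discrete valuation ring differ generically by $u\in T^1$. Then $u$ and $u^{-1}$ have bounded denominators and constant term $1$, so $u$ is integral by Gauss's lemma.

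Both $T$ and the elements $t^\nu$ act on (2.1). The locus in $\Lambda$ where $\varphi(0)$ is regular is dense, and is a single $T(\!(t)\!)$-orbit [Ngô]. Thus $\mathbb X$ permutes the components of $\Lambda$ simply transitively. These components are compact and form a locally finite family.

### 2.2. The Kostant section

Choose a Borel subgroup $B'=T'U'$ and a principal nilpotent $f$ such that $\psi_1$ lies in a Kostant slice contained in $f+\mathfrak b'$. Any Borel subalgebra containing $\psi_1$ is then opposite to $\mathfrak b'$. Let $b_0=t^{-(d-1)\rho^\vee}$, with $\rho^\vee$ taken for $(B',T')$.

**2.2.1. Lemma.** *The fiber $\kappa$ of $\mathcal M\to\mathrm{Bun}$ over $b_0$ is a section of the Hitchin map. In particular it is closed, and it meets $\Lambda$ transversally at one regular point $p_0$.*

*Proof.* Let $\varphi\in\mathsf L_{b_0}\cap(\gamma+\mathfrak k^\perp)$. Comparing degrees in $t$ gives $\varphi-\gamma\in\mathfrak b'(F_\infty)$. Since $\mathfrak b'\cap\mathfrak u=0$, we get $t^{1-d}\varphi\in\psi_1+t^{-d}\mathfrak b'(\mathcal O_\infty)$.

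Apply Kostant's isomorphism $U'\times(\text{slice})\cong f+\mathfrak b'$ over $\mathbb C[t]$ and over $\mathcal O_\infty$. The unique element of $U'(F_\infty)$ that conjugates $t^{1-d}\varphi$ into the slice lies in $\mathbf K\cap\mathrm{Ad}(b_0)G[t]$. Conversely, the slice provides such a $\varphi$ over every point of $\mathfrak A$. ∎

We let $C_\nu$ be the component containing $t^\nu p_0$.

### 2.3. A height function

Let $\omega$ be a Weyl conjugate of a fundamental coweight. Let $\mathcal M_\omega\subset\mathcal M$ be the locus $(\omega,\varphi)=(\omega,\gamma)$ in (2.1).

**2.3.1. Lemma.** *There is a function $\ell:\mathcal M\to\mathbb Z\cup\{-\infty\}$, invariant under $T$ and rotation, with the following properties.*

1. *The sets $\{\ell\ge C\}$ are closed, and $\ell(t^\nu m)=\ell(m)+(\omega,\nu)$.*
2. *If $p\mathsf L_g\subset\mathsf L_{g'}\subset p^{-1}\mathsf L_g$ for a polynomial $p\neq0$, then $\ell(g')\ge\ell(g)-C$, with $C$ depending only on $\deg p$.*
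3. *Let $Q\subset\mathcal M$ be compact. Then $\ell$ is bounded below on $Q\cap\mathcal M_\omega$, and on the set of limits of sequences $\omega(s_i)m_i$ with $m_i\in Q$ and $s_i\to0$.*

*Proof.* Choose a weight basis $w_i$ of $\mathfrak g$, with weights $\lambda_i$. For an integer vector $n$, put
$$\mathsf O_n=\bigoplus t^{n_i-1}\mathcal O_\infty w_i,\qquad \ell(n)=\sum n_i\lambda_i(\omega).$$
For a $\mathbb C[t]$-lattice $\mathsf L$, let $\mathcal N(\mathsf L)$ be the set of $n$ with $\mathsf L\oplus\mathsf O_n=\mathfrak g(F_\infty)$. It is nonempty by the Birkhoff decomposition. Define $\ell(g)$ as the infimum of $\ell$ on $\mathcal N(\mathsf L_g)$. The condition $n\in\mathcal N(\mathsf L_g)$ is the nonvanishing of a $T^1$-invariant section $\theta_n$ of the determinant bundle. This gives (1).

Suppose that $\mathsf L'\subset\mathsf L$ has colength one and $n\in\mathcal N(\mathsf L)$. The lattice $\mathsf L$ has a $\mathbb C[t]$-basis $v_i\in t^{n_i}w_i+\mathsf O_n$. Some $v_i$ is not in $\mathsf L'$, and increasing that $n_i$ by one gives an element of $\mathcal N(\mathsf L')$. Also, multiplying a lattice by $p$ adds $\deg p$ to every $n_i$. So in (2) the two sets $\mathcal N$ lie within bounded distance of each other, which proves (2).

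For (3), cover $Q$ by finitely many sets $\{\theta_{n'}\ne0\}$. The ratio $\theta_n/\theta_{n'}$ has weight $\ell(n')-\ell(n)$ under $\omega$. Suppose that $m_i$ converges in $\{\theta_{n'}\neq0\}$. Then $\theta_n$ vanishes at $\lim\omega(s_i)m_i$ whenever $\ell(n)<\ell(n')$. This proves the assertion about limits.

On $\mathcal M_\omega$, any Galois conjugate $w\varphi$ of $\varphi$ over $\mathbb C(t)$ satisfies $(\omega,w\varphi)=(\omega,\gamma)$. By genericity, $w$ fixes $\omega$. Thus $\mathrm{Ad}(g^{-1})\omega$ is rational in $t$, with denominator a fixed power of the discriminant of $\varphi$. It follows that $\mathsf L_g$ is related as in (2), with $\deg p$ bounded, to a lattice graded by $\omega$. For a graded lattice, $\ell$ is constant on $\mathcal N$. Hence $\ell$ has uniformly bounded oscillation on $\mathcal N(\mathsf L_g)$, and the finite cover gives the bound. ∎

## 3. Microsheaves and the Tamarkin category

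In this section we give a sheaf-theoretic model for all microsheaves on $\mathcal M$.

### 3.1. Recollections

**3.1.1. Tamarkin category.** Let $\mathcal P_{\mathbb C}=\ker\psi\backslash\mathsf{Gr}$, and let $q:\mathcal P_{\mathbb C}\to\mathcal P=\mathcal P_{\mathbb C}/i\mathbb R$. Then $\mathcal P$ is an $\mathbb R$-torsor over $\mathrm{Bun}$. We denote a fiber coordinate by $r$ and its dual by $\tau$.

For a manifold $S$, let $\mathcal D(S)$ be the category of sheaves on $\mathcal P\times S$, modulo those with singular support in $\{\tau\le0\}$. Write $\mathcal D=\mathcal D(\mathrm{pt})$. We identify real and holomorphic covectors. For $\mathcal F\in\mathcal D(S)$, let $SS(\mathcal F)\subset\mathcal M\times T^*S$ be the closure of the image of the part $\tau=1$ of the usual singular support.

Replacing $\mathcal P$ by $\mathbb R$ gives a category $\mathcal T(S)$. It is symmetric monoidal under convolution in $r$, and it acts on $\mathcal D(S)$. For a function $h$ on $S$, put $e^h=\Bbbk_{\{r+h\ge0\}}$. We use two standard facts.

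- **(T1)** For $\pi:S\times\mathbb R^n\to S$, every point of $SS(\pi_!\mathcal F)$ or $SS(\pi_*\mathcal F)$ is a limit of projections of points of $SS(\mathcal F)$ whose covectors along $\mathbb R^n$ tend to zero [GS, Theorem 1.16].
- **(T2)** Fourier transform along a factor $\mathbb R$ of $S$ is an equivalence. It exchanges position and covector in $SS$, up to sign [Ta, §3].

The group $A=\mathbb R_{>0}$ acts on $\mathcal P$ by $t\mapsto s^{-1}t$, with weight $d$ on $r$. Since $A$ is contractible, equivariant objects form a full subcategory $\mathcal D^A\subset\mathcal D$.

**3.1.2. Microsheaves.** The space $\mathcal M$ is the open subset $\{\tau>0\}$ of $T^*(\mathcal P/A)$. This gives a functor $M:\mathcal D^A\to\mu\mathrm{Sh}(\mathcal M)$. We call a microsheaf *constructible* if its support is a complex Lagrangian and its microstalks are perfect. We use the following facts.

- **(M1)** The sheaf $\mu\mathrm{Sh}$ is the sheafification of the microlocal quotients of the category of sheaves on $\mathcal P/A$. It agrees with the intrinsic sheaf for the quotient polarization [NS, §4]. In particular, every germ comes from $\mathcal D^A$. Morphisms are sections of $\mu hom$.
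- **(M2)** Microsheaves with complex Lagrangian support have a t-structure defined by the degrees of their microstalks. For objects of the heart, $\mu hom[\delta]$ is perverse [CKNS, Theorems 1.5 and 1.6]. Our action has weight $d$ rather than one, so one applies those results to $\bigoplus_{\zeta^d=1}\zeta^*\mathcal F$ and passes to summands.
- **(M3)** For constructible objects, the Verdier dual of $\mu hom(\mathcal F,\mathcal G)$ is $\mu hom(\mathcal G,\mathcal F)[2\delta]$ [KS, §8.4].
- **(M4)** For constructible objects with compact support, $\chi\,\mathrm{Hom}(\mathcal F,\mathcal G)$ is the intersection number of the characteristic cycles, up to a fixed sign. Indeed, the cycle of $\mu hom$ is the specialization of their product to the normal bundle of the diagonal [Gi], and Kashiwara's index theorem applies [KS, Chapter IX].

### 3.2. Microlocalization is an equivalence

The *strata* of $\mathrm{Bun}$ are the images of the $G(\mathcal O_\infty)$-orbits on $\mathsf{Gr}$. As $s\to0$, each stratum $Z$ retracts onto its fixed locus, which is a partial flag variety.

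**3.2.1. Theorem.** *The functor $M$ is an equivalence. The same holds over every open union of strata.*

*Proof.* By passing to a limit, we may work over a finite open union. Let $Z$ be a closed stratum in it, $j$ the inclusion of the complement, and $\mathcal M_Z$ the preimage of $Z$.

Near a fixed point $b=g_0t^\mu$ of $Z$, with $g_0\in G$, use the equivariant smooth chart
$$(w,y,z)\mapsto g_0\exp(y)\exp(z)\,n(w)\,t^\mu .$$
Here $y\in\mathfrak g$ is small, $z\in\bigoplus_{0<i<d}t^{-i}\mathfrak g$, and $n(w)$ is a product of root subgroups for $t^i\mathfrak g_\alpha$ with $0<i<\alpha(\mu)$. The chart trivializes $\mathcal P$, and $Z$ is given by $w=0$. The weights of $w,y,z,r$ are respectively negative, zero, in $(0,d)$, and $d$.

It follows that all covector coordinates have positive weight when $\tau=1$. So $\mathcal M_Z$ contracts to its fixed locus, and there is at most one fixed point $p$ over $b$. We claim that for $\mathcal F,\mathcal G\in\mathcal D^A$ the map
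$$(\Gamma_Z\mathcal Hom_{\mathcal D}(\mathcal F,\mathcal G))_b\longrightarrow(\Gamma_{\mathcal M_Z}\mu hom(\mathcal F,\mathcal G))_p\tag{3.1}$$
is an isomorphism. The target is understood to be zero if there is no $p$.

The argument combines two scalings, as in [BBMY2, §A.4]. Consider the space of triples $(u,v,\epsilon)$, where $u=(w,y,z,r)$, $v$ is a tangent vector and $\epsilon\ge0$. On $\epsilon>0$, pull back $\mathcal K=\mathcal Hom(\mathrm{pr}_1^*\mathcal F,\mathrm{pr}_2^!\mathcal G)$ by $(u-\epsilon v,u)$. Let $\widehat{\mathcal K}$ be the $*$-extension. Its restriction to $\epsilon=0$ is the specialization $\nu\mathcal K$ along the diagonal. Put
$$\Sigma=\{w=0,\ v\in\mathbb R_{\ge0}\partial_r\}.$$
Sections of $\widehat{\mathcal K}$ supported on $\Sigma$ compute the source of (3.1), because $\mathrm{Hom}_{\mathcal D}(\mathcal F,\mathcal G)=\mathrm{Hom}(\mathcal F\star\Bbbk_{[0,\infty)},\mathcal G)$. Sections of $\nu\mathcal K$ supported on $\Sigma$ compute the target, because $\mu hom$ is the Fourier–Sato transform of $\nu\mathcal K$.

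The sheaf $\widehat{\mathcal K}$ is equivariant for $(u,v,\epsilon)\mapsto(s\cdot u,\ s^{-d}(s\cdot v),\ s^d\epsilon)$. The attracting subspace is $\{w=0,\ v\in\mathbb R\partial_r\}$. The repelling subspace lies in $\epsilon=0$.

We now use hyperbolic localization [Br]. Relative to the fixed locus, sections supported on the attracting subspace equal compactly supported sections of the restriction to the repelling one. This holds for arbitrary equivariant sheaves: both are the cohomology of a box relative to its exit face, which is independent of the size of the box by the microlocal Morse lemma. So $\widehat{\mathcal K}\to\nu\mathcal K$ induces an isomorphism on sections supported on $\Sigma$. This proves (3.1).

The cohomology of a conic sheaf on $Z$ or $\mathcal M_Z$ is computed on the fixed locus. Hence (3.1) and induction on strata show that $M$ is fully faithful.

Now let $\mathcal H$ be a microsheaf. By induction it equals $M\mathcal F$ away from $\mathcal M_Z$. By (M1) and (3.1), the sheaf $\Gamma_{\mathcal M_Z}\mu hom(j_!\mathcal F,\mathcal H)$ vanishes at the fixed points. So the isomorphism extends to a map $Mj_!\mathcal F\to\mathcal H$. Passing to its cone, we may assume that $\mathcal H$ is supported on $\mathcal M_Z$.

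Near a fixed point $p$, write $\mathcal H=M\mathcal G$. Then $\mathcal G'=j_*j^*\mathcal G$ is supported on $\mathcal M_Z$ near $p$, so (3.1) gives $\mu hom(\mathcal G',\mathcal G')_p=0$. Thus $\mathcal H\cong M\Gamma_Z\mathcal G$ near $p$. By conicity this holds over the preimage of a neighborhood of $b$ under the retraction of $Z$. These local objects glue by full faithfulness. ∎

From now on we identify the two categories. We put $\mathcal A=\mu\mathrm{Sh}_\Lambda(\mathcal M)$. The inclusion $\mathcal A\subset\mathcal D^A$ preserves limits and colimits, so it has a left adjoint $\Pi$.

### 3.3. Kirillov category and the Whittaker object

Let $\mathrm{Kir}$ be the category of $\mathbb G_m$-equivariant algebraically constructible complexes on $\mathcal P_{\mathbb C}$, modulo the $\mathbb G_a$-equivariant ones. The functor $q_!:\mathrm{Kir}\to\mathcal D^A$ and its versions with parameters commute with convolution, Hecke operators and $!$-pushforward. The composition $Mq_!$ is the microlocalization functor of [BBMY2, §3.3]. We normalize degrees so that it is t-exact.

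We call an object *algebraic* if it is a summand of $q_!\mathcal G$, with $\mathcal G$ of bounded perverse amplitude. Algebraic objects are constructible.

Let $c\in\mathcal D^A$ be the extension by zero of the constant sheaf on the point $b_0\in\mathcal P$. It is algebraic. Over an open union of strata in which $b_0$ is closed, it is a rank one microsheaf on $\kappa$. Since $\kappa$ is closed in $\mathcal M$, the left adjoint of restriction extends this microsheaf by zero. Theorem 3.2.1 therefore gives $SS(c)=\kappa$.

By Lemma 2.2.1, we may shift $c$ so that $\mathrm{Hom}(c,-)$ is the microstalk at $p_0$ on $\mathcal A$. This functor is t-exact and preserves colimits. Hence
$$\mathcal W=\Pi c$$
is a compact object of $\mathcal A^{\le0}$.

## 4. Hecke operators

We study Hecke operators microlocally, allowing the points of modification to collide.

### 4.1. A singular support estimate

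Let $H_V^{(N)}:\mathcal D\to\mathcal D(X^{(N)})$ be obtained from the $N$-fold Hecke operator by pushing forward to the symmetric power and taking $S_N$-invariants. We identify a divisor $D$ with a monic polynomial $p_D$. A covector at $D$ is an element $\xi\in\mathbb C[t]/p_D$.

**4.1.1. Theorem.** *Suppose that $((g',\varphi),D,\xi)\in SS(H_V^{(N)}\mathcal F)$. Then $g'$ is a modification along $D$, of type bounded in terms of $V$ and $N$, of some $g$ with $(g,\varphi)\in SS(\mathcal F)$. Moreover,*
$$\prod_\mu\big(\xi-(\mu,\varphi)\big)\equiv0\pmod{p_D}.\tag{4.1}$$

The product is over the weights of $V$. It is a polynomial in $\xi$ with coefficients in $\mathbb C[t]$. The content of (4.1) is that it holds with the multiplicities of $D$.

*Proof.* As in [BBMY2, §6.6], computations take place in smooth finite-dimensional quotients of $\mathsf{Gr}$. The functor is given by a $G(F_\infty)$-invariant kernel on $\mathsf{Gr}\times\mathsf{Gr}\times X^{(N)}$. Its fiber over $1$ is a shifted perverse sheaf $\mathcal S$ on the Beilinson–Drinfeld Grassmannian. Over $D=\sum n_jx_j$, this sheaf is the product of the Satake sheaves of the representations $\mathrm{Sym}^{n_j}V$.

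By invariance, the two covectors in the singular support of the kernel are given by the same $\varphi$. So the kernel is non-characteristic, and its support is proper. By [KS, §5.4], it remains to prove (4.1) on $SS(\mathcal S)$. It is enough to do so at a general point of each component.

Such a component is the conormal variety of a $G[t]$-stable subvariety $S$, which is generically a family of orbits. At a general covector, $\varphi(x_j)$ is a general element of a parabolic subalgebra, so it is regular semisimple. Acting by $G[t]$, we may assume that $\varphi\in\mathfrak t[t]$ modulo a high power of $p_D$. The error is conormal to the whole support of $\mathcal S$ and may be dropped. Since $\varphi$ is regular along $D$, the base point $z$ is then fixed by $T$.

Choose a $T$-stable normal slice $\Sigma$ to $S$ at $z$, and a $T$-invariant function $f$ with $df_z=(\varphi,\xi)$. The vanishing cycles of $f$ on $\mathcal S|_\Sigma$ at $z$ are nonzero and lie in one degree. So their Euler characteristic is nonzero. It may be computed on the $T$-fixed locus.

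At a fixed point, the stalk Euler characteristic of a Satake sheaf is a weight multiplicity, up to a locally constant sign. Let $\mu_i$ be the weights of a basis of $V$. On the fixed locus, the stalk Euler characteristic of $\mathcal S$ therefore counts, up to sign, the fibers of the finite map
$$\alpha:\coprod_{\sum N_i=N}\prod_iX^{(N_i)}\to\mathsf{Gr}^T\times X^{(N)},\qquad(D_i)\mapsto\Big(\prod p_{D_i}^{\mu_i},\ \sum D_i\Big).$$

As $z$ is general in $S^T$, the germ of $S^T$ lifts through each point of $\alpha^{-1}(z)$. Hence $\alpha$ is transversal to $\Sigma^T$. Since the Euler characteristic is nonzero, $f\circ\alpha$ has a critical point over $z$ on the manifold $\alpha^{-1}(\Sigma)$. Since $df_z$ is conormal to $S$, we have $d(f\circ\alpha)=0$ at that point.

This equation says that $\xi\equiv(\mu_i,\varphi)\pmod{p_{D_i}}$ for every $i$. Multiplying these congruences gives (4.1). ∎

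### 4.2. Modification at one point

Take $N=1$, and consider the locus where $\varphi(x)$ is regular semisimple. There the proof shows that the singular support of the kernel is a disjoint union of smooth branches. They are indexed by the weights $\mu$ of $V$, and have multiplicity $\dim V_\mu$. On the branch $\mu$ we have $\xi=(\mu,\varphi(x))$, and the modification is a symplectomorphism $\eta_{\mu,x}$.

Thus each branch acts as $V_\mu$ tensored with a quantized contact transformation [KS, §7.2]. This transformation is holomorphic, so it is t-exact up to a shift. The shift is zero because Hecke operators at a point commute with Verdier duality.

In (2.1), choose $g$ holomorphic on $\rho\le|t|<\infty$ and regard it as a clutching function. One $\rho$ works over any bounded part of $\mathfrak A$. For $|x|>\rho$, the map $\eta_{\mu,x}$ replaces $g$ by
$$(1-x/t)^{-\mu}g=\mu(-1/x)\;t^\mu\,(1-t/x)^{-\mu}g.\tag{4.2}$$
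On $\Lambda$ this formula holds for all $x\neq0$. In particular $\eta_{\mu,x}(C_\nu)=C_{\nu+\mu}$.

**4.2.1. Lemma.**

1. *If $\mathcal G\in\mathrm{Kir}$ is perverse, then so are $H_V\mathcal G[1]$ and the fiber $H_{V,0}\mathcal G$.*
2. *Let $(g,\varphi)\in\mathcal M$. Suppose that for all $x$ in a nonempty open set, every eigenvalue of $\gamma(x)$ on $\mathbb V$ is an eigenvalue of $\varphi(x)$. Then $\varphi=\gamma$.*

*Proof.* (1) Project a component of $SS(H_V\mathcal G)$ to $\mathfrak A\times T^*X$. The Hitchin functions Poisson commute, so the general fibers of the image over $\mathfrak A$ are coisotropic in $T^*X$. By (4.1) they are finite over $X$, so they dominate $X$.

Hence $\varphi(x)$ is regular semisimple at a general point of the component, and the description by branches gives perversity. Restriction to $x=0$ is non-characteristic by (4.1).

(2) For each weight $\mu$ there is a weight $\mu'$ with $(\mu,\gamma)=(\mu',\varphi)$. Comparing leading terms gives $\mu=\mu'$ by genericity. These weights span $\mathfrak t$. ∎

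**4.2.2. Lemma.** *The category $\mathcal A$ is nonzero.*

*Proof.* Let $\mathrm{Eis}_\nu\in\mathcal D^A$ be the $!$-pushforward of the constant sheaf on $(U(F_\infty)\cap\mathbf K)\backslash U(F_\infty)t^\nu G[t]/G[t]$. Then $\mathrm{Eis}_0$ is a skyscraper, so it is nonzero.

Stratify the Hecke correspondence by semi-infinite orbits. By [MV], the stratum of weight $\mu$ contributes $V_\mu$. We have $(t-x)^\mu=(1-x/t)^\mu t^\mu$, and $\operatorname{Re}\psi((1-x/t)^\mu)=-h_\mu(x)$. Hence $H_{\mathbb V}\mathrm{Eis}_\nu$ is filtered by shifts of
$$\mathbb V_\mu\otimes\mathrm{Eis}_{\nu+\mu}\boxtimes e^{h_\mu}.$$
These terms have disjoint singular supports over $X^\circ$. Taking $\nu=-\mu$ and applying (4.1), we see that Lemma 4.2.1(2) applies at every point of $SS(\mathrm{Eis}_0)$. So $\mathrm{Eis}_0\in\mathcal A$. ∎

### 4.3. Averaging over the curve

Let $\mathcal R$ be the tensor product of $\mathcal T(\mathrm{pt})$ with the Betti version of $\mathrm{Rep}(G^\vee)_{\mathrm{Ran}(X)}$ [AGKRRV]. It is a symmetric monoidal category acting on $\mathcal D$. There is a symmetric monoidal functor $V\mapsto\mathsf H_V\in\mathcal R\otimes\mathrm{Sh}(X)$ such that $\mathsf H_V$ acts as $H_V$.

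**4.3.1. Proposition.** *Let $\sigma\in\mathcal T(X^\circ)$ be locally isomorphic to $\bigoplus_{\mu'\in\Xi}e^{-h_{\mu'}}$, for a finite multiset $\Xi$. Put $a=\Gamma_c(X^\circ,\mathsf H_V\otimes\sigma)[2]$. For $N>N_0=d\,|\Xi|\dim V$ and $\mathcal F\in\mathcal D$, we have*
$$\mathrm{Sym}^N(a)\mathcal F=\Gamma_c(\mathbb G_m,\mathcal K).$$
*Here $\mathcal K\in\mathcal D(\mathbb G_m)$ is locally constant along $\mathbb G_m$, and is supported where $\prod_{\mu,\mu'}((\mu,\varphi)-(\mu',\gamma))=0$.*

*Proof.* The left side is the compactly supported integral of an object $\mathcal K'$ over $(X^\circ)^{(N)}$. Split $\sigma$ near a divisor $D$. Then $\mathcal K'$ is a sum of pushforwards of compositions of the functors $H_V^{(N_{\mu'})}$, twisted by exponentials. Write the covector as $\zeta\,dt/t$. Theorem 4.1.1 gives the following equation on $SS(\mathcal K')$:
$$\prod_{\mu,\mu'}\big(\zeta-t(\mu,\varphi)+t(\mu',\gamma)\big)=0\quad\text{in }H^0(D,\mathcal O(N_0\infty)|_D).\tag{4.3}$$

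Compactify to $(\mathbb P^1)^{(N)}=\mathbb P^N$. The logarithmic cotangent space at $D$ is $H^0(\mathcal O_D)\,dt/t$. So (4.3) is a closed condition on the logarithmic cotangent bundle.

Let $\mathrm{Nm}(D)$ be the product of the points of $D$, and put $\mathcal K=\mathrm{Nm}_!\mathcal K'$. For $p_D=\sum p_it^i$, let $\varrho(D)=\log(\sum|p_i|^2/|p_0p_N|)$. This function is proper, and $d\varrho$ is bounded in the logarithmic cotangent bundle.

Push forward first by $(\mathrm{Nm},\varrho)$, and then along $\mathbb R$ using (T1). Any point of $SS(\mathcal K)$ with covector $s\,d\log\mathrm{Nm}$ then gives a solution of (4.3) with $\zeta=s$, for some $D\in\mathbb P^N$.

The left side of (4.3) is now a polynomial of degree at most $N_0<N$, so it vanishes identically. Its value at $t=0$ is a power of $s$. Hence $s=0$, and both assertions follow. ∎

## 5. The spectral action

We show that Hecke operators on $\mathcal A$ carry Stokes structures, and deduce an action of $\mathrm{QCoh}(Y)$.

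### 5.1. The stack of Stokes data

Fix $B_0^\vee$ and $B_1^\vee$, with intersection $T^\vee$. Each further Borel subgroup is chosen in an open Bruhat cell, and the last must be opposite to $B_0^\vee$. So $R$ is the localization, at an element of degree zero, of a polynomial ring in $2\delta$ variables. The degrees of the variables are the coroots of $G$, each repeated $d-1$ times. The origin is $y_0$. Let $L_\mu$ be the free $R$-module on a generator of degree $\mu$.

Choose $2d$ equally spaced rays from $0$ in general position. They bound sectors $\Omega_j$. Attach the groups $B^\vee_j$ to the rays. Over $\Omega_j$, decompose $V=\bigoplus V^j_\mu$ under $B_j^\vee\cap B_{j+1}^\vee$. We label the weights so that the two Borel subgroups preserve the filtrations by $h_\mu$ on the two boundary rays. Then $V^0_\mu=V_\mu\otimes L_\mu$.

The objects $\bigoplus_\mu V^j_\mu\otimes e^{h_\mu}$ are quotients of the constant sheaf $V$. They glue to the *universal Stokes sheaf* $\sigma_V\in\mathrm{QCoh}(Y)\otimes\mathcal T(X)$. The functor $V\mapsto\sigma_V$ is symmetric monoidal.

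### 5.2. Construction of the action

Let $\mathcal D_\Lambda\subset\mathcal D$ consist of all objects with $SS\subset\Lambda$, so that $\mathcal A=\mathcal D_\Lambda\cap\mathcal D^A$. It is stable under $\mathcal R$ by Theorem 4.1.1 and (T1). Let $\mathcal R'$ be the quotient of $\mathcal R$ by the ideal of objects that act by zero on $\mathcal D_\Lambda$.

**5.2.1. Proposition.** *There is a symmetric monoidal functor $\mathrm{QCoh}(Y)\to\mathcal R'$ that takes $\sigma_V|_{X^\circ}$ to $\mathsf H_V|_{X^\circ}$. The resulting action preserves $\mathcal A$.*

*The functors $L_\mu$ are t-exact. They come from an action of $\mathbb X$ on the sheaf of categories $\mu\mathrm{Sh}_\Lambda$, covering the translations $\eta_{\mu,x}$ for a fixed $x\in\Omega_0$.*

*Proof.* *Step 1: splitting over sectors.* For $z\in\mathbb C$, put $h_z=\operatorname{Re}(zx^d/d)$. For a convex open sector $\Omega$ in the coordinate $x^d$, a direct calculation gives
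$$\Gamma_c(\Omega,e^{h_z})[2]=\begin{cases}\mathbf 1&\text{if }h_z\ge0\text{ on }\Omega,\\0&\text{otherwise.}\end{cases}\tag{5.1}$$
In that coordinate $\Omega_j$ is a half-plane. Every nonzero $h_\mu$ takes both signs on it.

Put $V_z^j=\Gamma_c(\Omega_j,\mathsf H_V\otimes e^{-h_z})[2]\in\mathcal R'$. We claim that the adjunction map
$$\mathsf H_V|_{\Omega_j}\to\bigoplus_zV_z^j\otimes e^{h_z}\tag{5.2}$$
is an isomorphism, where $z$ runs over the eigenvalues of $\psi_1$ on $V$.

Apply it to $\mathcal F\in\mathcal D_\Lambda$. By (4.1), the covectors of $H_V\mathcal F$ along $\Omega_j$ are among the $dh_z$. Use (T2) in the direction parallel to the boundary of the half-plane. The support of the transform is a disjoint union indexed by $z$, so $H_V\mathcal F$ splits accordingly. Each summand, twisted by $e^{-h_z}$, is constant along $\Omega_j$. Now (5.1) proves the claim.

By (5.1) there are no morphisms between different summands of (5.2). So the splitting is canonical and compatible with tensor products. For a given $V$, it extends slightly across the boundary rays, as one sees by rotating the half-plane.

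Since $H_V\mathcal F$ is non-characteristic over $X$, specialization to $0$ identifies $\bigoplus_zV^j_z$ with $\mathsf H_V|_0$. Apply (5.1) to the overlap of two adjacent sectors. It shows that their gradings of $\mathsf H_V|_0$ induce the same filtration, for the order of the $h_z$ on the common ray.

*Step 2: the homotopy category.* Let
$$\mathsf S=\bigoplus_{V\text{ irreducible}}V^*\otimes H^0\mathrm{Hom}_{\mathcal R'}(\mathbf 1,\mathsf H_V|_0).$$
This is a commutative $G^\vee$-algebra. The functor $V\mapsto\mathsf H_V|_0$ extends to a fully faithful tensor functor from equivariant finitely generated projective $\mathsf S$-modules to the homotopy category of $\mathcal R'$. Step 1 thus gives $2d$ tensor gradings of the functor $V\mapsto V\otimes\mathsf S$. Their conjugacy classes are locally constant on $\operatorname{Spec}\mathsf S$.

For fundamental $V$ and every eigenvalue $z$, the object $V^j_z$ acts conservatively on $\mathcal D_\Lambda$, by §4.2. So it is not killed by any nonzero invariant idempotent of $\mathsf S$. Compare the largest degrees in the fundamental representations, for a general linear order on $\mathbb C$. It follows that the gradings are everywhere conjugate to the grading by $\psi_1$.

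The centralizer of that grading is $T^\vee$. So the gradings and their common filtrations define a map $\operatorname{Spec}\mathsf S/G^\vee\to Y$. We obtain a tensor functor from vector bundles on $Y$ to the homotopy category of $\mathcal R'$.

*Step 3: lifting.* In characteristic zero, an invertible object with vanishing exterior square defines a symmetric monoidal functor from $\mathrm{Rep}(\mathbb G_m)$ [Iw]. This lifts the restriction of our functor to $\mathrm{Rep}(T^\vee)$. Since $R$ is a localization of a free commutative algebra there, the functor lifts to $\mathrm{QCoh}(Y)$.

The objects $\sigma_V|_{X^\circ}$ and $\mathsf H_V|_{X^\circ}$ are glued from the same pieces by homotopic maps. There are no triple overlaps, so they are isomorphic.

*Step 4: locality.* The splitting (5.2) is $A$-equivariant. Hence the $L_\mu$, and therefore all of $\mathrm{QCoh}(Y)$, preserve $\mathcal A$.

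For a fundamental coweight $\omega$, the functor $L_\omega$ is the microlocal part of the Hecke operator of highest weight $\omega$ at $\xi=(\omega,\gamma(x))$. By genericity it is the single branch $\eta_{\omega,x}$ of §4.2. The commutation isomorphisms between these functors come from Hecke kernels at two points, so they are local as well. This gives the last assertion. ∎

### 5.3. The algebra $\mathcal E$

Define $\Phi:\mathcal A\to\mathrm{QCoh}(Y)$ by $\Phi(\mathcal F)_\nu=\mathrm{Hom}(L_\nu\otimes\mathcal W,\mathcal F)$. By Proposition 5.2.1, this is the microstalk along $C_\nu$. So $\Phi$ is t-exact, conservative and continuous. Therefore
$$\mathcal A\cong\mathcal E\text{-mod}(\mathrm{QCoh}(Y)),\qquad\mathcal E=\Phi(\mathcal W).\tag{5.3}$$
The algebra $\mathcal E$ lies in degrees $\le0$, and it is nonzero by Lemma 4.2.2. It remains to prove that $\mathcal E=R$.

## 6. Finiteness

We prove that $H^0\mathcal E$ is a finitely generated $R$-module, and that the fibers of $\mathcal E$ are bounded.

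### 6.1. Boundedness of the averaging functors

We use a second copy of $R$ as a ring of coefficients. Let $\sigma'_V$ be the pullback of $\sigma_V$ to its spectrum, regarded as a sheaf of $R$-modules. Put
$$\mathsf E=\mathsf H_{\mathbb V}\otimes\sigma'_{\mathbb V^*},\qquad a=\Gamma_c(X^\circ,\mathsf E)[2].$$

We first compare $\sigma'=\sigma'_{\mathbb V^*}$ with the Kirillov model. Let $\widetilde\sigma$ be the average of $q^*\sigma'$ over the unit circle, which acts on $X\times\mathbb C$ with weights $(1,d)$. Its singular support lies in the zero section and the conormals to the graphs of the functions $(\mu,\psi_1)x^d/d$. So $\widetilde\sigma$ is algebraically constructible, and its microstalks lie in one degree.

In $q_!\widetilde\sigma$, a rotation $\zeta$ contributes zero unless $\zeta^d=1$. Hence $q_!\widetilde\sigma$ is a shift of $\bigoplus_{\zeta^d=1}\zeta^*\sigma'$. In particular, $a$ preserves algebraic objects.

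**6.1.1. Proposition.** *If $\mathcal F$ is algebraic, then the perverse amplitude of $\mathrm{Sym}^N(a)\mathcal F$ is bounded independently of $N$.*

*Proof.* We may assume that $\mathcal F=q_!\mathcal G$ with $\mathcal G$ perverse. The microstalks are perfect over $R$. So it suffices to give a uniform bound after specializing $R$ to a field.

Let $j:X^\circ\to X$. Put
$$\bar a=\Gamma_c(X,\mathsf E)[2],\qquad b=\Gamma_c(X,\mathsf E\otimes j_*\Bbbk)[1].$$
There are triangles
$$\mathsf E|_0\to\bar a\to b[1],\qquad\mathsf E|_0[1]\to a\to\bar a.\tag{6.1}$$

We claim that $b$, with $\widetilde\sigma$ in place of $\sigma'$, is t-exact on $\mathrm{Kir}$. Let $\mathcal K$ be the convolution of $H_{\mathbb V}\mathcal G[1]$ with $\widetilde\sigma$, suitably normalized. It is perverse by Lemma 4.2.1(1), and it is non-characteristic over $X$.

So $b\,\mathcal G$ is the integral of $j^*\mathcal K$ with $*$-extension at $0$ and $!$-extension at $\infty$. This is both a $!$-pushforward along $\mathbb P^1\setminus\{\infty\}$ and a $*$-pushforward along $\mathbb P^1\setminus\{0\}$. The claim follows from Artin vanishing.

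Consequently $\mathrm{Sym}^N(b[1])\mathcal F$ lies in the single perverse degree $-N$. By (6.1), its microstalks have the same Euler characteristics as those of $\mathrm{Sym}^N(a)\mathcal F$. For $N>N_0$ these vanish, since by Proposition 4.3.1 the latter object is the cohomology of a local system on $\mathbb G_m$. Therefore
$$\mathrm{Sym}^N(b[1])\mathcal F=0\qquad(N>N_0).$$

By (6.1), $\mathrm{Sym}^N(a)\mathcal F$ is filtered by the objects
$$\textstyle\bigwedge^i(\mathsf E|_0)[i]\otimes\mathrm{Sym}^k(\mathsf E|_0)\otimes\mathrm{Sym}^l(b[1])\,\mathcal F .$$
Here $i\le(\dim\mathbb V)^2$ and $l\le N_0$. The functor $\mathsf E|_0$ is t-exact by Lemma 4.2.1(1). This gives the bound. ∎

### 6.2. The determinant

Let $\Delta\in\mathrm{QCoh}(Y\times\operatorname{Spec}R)$ be the pushforward of the structure sheaf along the graph of $\operatorname{Spec}R\to Y$. It is a commutative algebra.

**6.2.1. Proposition.** *Let $\mathcal F$ be algebraic. The unit map*
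$$\Pi\mathcal F\otimes R\to\Delta\otimes\Pi\mathcal F$$
*factors through a bounded constructible microsheaf $\mathcal G$ of $R$-modules supported on $\Lambda$. If a function $\ell$ from Lemma 2.3.1 is bounded below on $SS(\mathcal F)$, we may take it to be bounded below on $SS(\mathcal G)$.*

*Proof.* Over $\Omega_0$, adjunction gives a map $m:\mathsf H_{\mathbb V}\to a\otimes\sigma'_{\mathbb V}$. Let $v=\dim\mathbb V$. Since $\bigwedge^v\mathbb V$ is trivial, the top exterior power of $m$ gives
$$\det:\mathbf 1\to\mathrm{Sym}^v(a).$$
Put $\mathcal F_i=\mathrm{Sym}^{iv}(a)(\mathcal F\otimes R)$. Multiplication by $\det$ gives maps $\mathcal F_i\to\mathcal F_{i+1}$.

By Cramer's rule, the map $\mathcal F_i\boxtimes\sigma'_{\mathbb V}\to\mathcal F_{i+1}\boxtimes\sigma'_{\mathbb V}$ factors through an object of the form $H_{\mathbb V}\mathcal F'$. Let $p=(g,\varphi)\notin\Lambda$. By Lemma 4.2.1(2), there are $x$ and $\mu$ such that $\xi=(\mu,\gamma(x))$ is not an eigenvalue of $\varphi(x)$.

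By (4.1), $H_{\mathbb V}\mathcal F'$ vanishes microlocally at $(p,x,\xi)$. On the other hand, $\sigma'_{\mathbb V}$ has a nonzero free microstalk at $(x,\xi)$. Hence $\mathcal F_i\to\mathcal F_{i+1}$ is zero on all microstalks outside $\Lambda$.

By Proposition 6.1.1, all $\mathcal F_i$ lie in one range of $n$ consecutive perverse degrees. Consider bounded constructible microsheaves supported on $\bigcup_{i\le n}SS(\mathcal F_i)$, modulo those supported on $\Lambda$. This quotient inherits a t-structure, and our maps are zero on its cohomology objects.

A composition of $n$ such maps vanishes in the quotient. Hence $\det^n:\mathcal F_0\to\mathcal F_n$ factors through an object $\mathcal G$ as required. The assertion about $\ell$ follows from Theorem 4.1.1, (T1) and Lemma 2.3.1(1),(2).

Both $a$ and its right adjoint preserve $\mathcal A$, by Theorem 4.1.1 and (T1). So $\Pi$ commutes with $\mathrm{Sym}^N(a)$. Thus $\det^n$, applied to $\Pi\mathcal F$, also factors through $\mathcal G$.

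On $\mathcal A$ we may replace $\mathsf H_{\mathbb V}$ by $\sigma_{\mathbb V}$, by Proposition 5.2.1. Over $\Delta$ we have $\sigma_{\mathbb V}\cong\sigma'_{\mathbb V}$. This isomorphism gives a map of algebras $\mathrm{Sym}(a)\to\Delta$ that takes $\det$ to $1$. Composing with it finishes the proof. ∎

Taking the microstalk along $C_\nu$, we get a factorization of the multiplication map:
$$\Phi(\Pi\mathcal F)_\nu\otimes R\to\Phi(\mathcal G)_\nu\to\Phi(\Pi\mathcal F).\tag{6.2}$$
The middle term is a perfect $R$-module.

**6.2.2. Corollary.** *Put $\mathcal B=H^0\mathcal E$.*

1. *Each $\mathcal B_\nu$ generates a finitely generated $R$-submodule of $\mathcal B$.*
2. *For every field-valued point $y:R\to\Bbbk'$, the complex $\mathcal E\otimes_R\Bbbk'$ is bounded.*

*Proof.* Take $\mathcal F=c$. Part (1) follows from (6.2).

For (2), specialize the coefficients at $y$ and tensor with the algebra $\Delta_y$. We see that $\Delta_y\otimes\mathcal W$ is a retract of $\Delta_y\otimes\mathcal G_y$. The latter is bounded because $R$ is regular. The microstalks of the former are $\mathcal E\otimes_R\Bbbk'$. ∎

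### 6.3. Finite generation

Corollary 6.2.2(1) does not bound the degrees of generators. For that we use a rank one averaging functor.

**6.3.1. Proposition.** *The $R$-module $\mathcal B$ is finitely generated.*

*Proof.* Let $\omega$ and $\ell$ be as in §2.3. Let $V$ be the fundamental representation with extremal weight $\omega$. For $N>d\dim V$, put
$$a_\omega=\Gamma_c(X^\circ,\mathsf H_V\otimes e^{-h_\omega})[2],\qquad\mathcal F=\mathrm{Sym}^N(a_\omega)\,c.$$
The object $\mathcal F$ is algebraic.

*Step 1: $\ell$ is bounded below on $SS(\mathcal F)$.* By conicity we may work over a bounded neighborhood of $\gamma$ in $\mathfrak A$. Let $T_\omega=\{\omega(s):0<|s|\le1\}$. We claim that
$$SS(a_\omega^{\,i}c)\subset T_\omega Q_i\cup\{\ell\ge-C_i\}$$
for some compact sets $Q_i$ and constants $C_i$. This holds for $i=0$, since $SS(c)=\kappa$.

For the inductive step, apply (T1) in the coordinate $\log x$. Every point of $SS(a_\omega^{\,i+1}c)$ is a limit of modifications of points of $SS(a_\omega^{\,i}c)$, at points $x_n$ with $x_n(\xi_n-(\omega,\gamma(x_n)))\to0$.

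If $|x_n|$ exceeds a fixed constant, genericity forces the modification to be $\eta_{\omega,x_n}$. By (4.2), these modifications take a compact set into $T_\omega$ times a compact set. Modifications at bounded $x_n$ take a compact set into a compact set. All modifications commute with $T$. The claim now follows from Lemma 2.3.1.

By Proposition 4.3.1 and genericity, we also have $SS(\mathcal F)\subset\mathcal M_\omega$. Lemma 2.3.1(3) completes Step 1.

*Step 2: vanishing in a half-space.* Apply Proposition 6.2.1 to $\mathcal F$. We have $\ell(t^\nu p_0)=\ell(p_0)+(\omega,\nu)$. So (6.2) gives
$$\Phi(\Pi\mathcal F)_\nu=0\qquad\text{for }(\omega,\nu)\ll0.$$

Let $I\subset R$ be generated by the variables of degree $-\alpha$ with $(\omega,\alpha)>0$. Modulo $I$, every graded endomorphism of $V\otimes R$ preserves the kernel of the projection to $L_\omega$. So this projection induces a map $\sigma_V\to(L_\omega/I)\otimes e^{h_\omega}$.

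Integrating it, and using (5.2) on $\Omega_0$, we get maps $L_\omega\to a_\omega\to L_\omega/I$. Their composition is the projection. Hence the projection
$$L_{N\omega}\otimes\mathcal E\to L_{N\omega}\otimes\mathcal E\otimes R/I$$
factors through $\Phi(\Pi\mathcal F)$. It is surjective on $H^0$. Therefore
$$\mathcal B_\nu=(I\mathcal B)_\nu\qquad\text{for }(\omega,\nu)\ll0.\tag{6.3}$$

*Step 3.* Let $\nu$ be long. Choose positive roots so that $-\nu$ is dominant. Choose the simple coroot $\alpha_i$ for which $-(\nu,\alpha_i)$ is largest, and let $\omega=\omega_i$.

Then (6.3) applies to $\nu$. Every coroot $\alpha$ with $(\omega,\alpha)>0$ satisfies $(\nu,\alpha)\le(\nu,\alpha_i)\ll0$, so $|\nu+\alpha|<|\nu|$. There are only finitely many $\omega$. Thus $\mathcal B$ is generated in finitely many degrees, and we conclude by Corollary 6.2.2(1). ∎

## 7. The equivalence

We use duality to show that $\mathcal E$ is a vector bundle, and the index theorem to compute its rank.

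### 7.1. Duality for periodic microsheaves

Let $y$ be a point of $\operatorname{Spec}R$ over an algebraically closed field $\Bbbk'$. Extend coefficients to $\Bbbk'$. Let $O$ be the $T^\vee$-orbit of $y$, and let $k=\dim O$. Then $\mathcal O(O)=\Bbbk'[\mathbb X_y]$. Here $\mathbb X_y\cong\mathbb Z^k$ is generated by the degrees of the homogeneous functions that do not vanish at $y$.

By (5.3), graded modules over $\mathcal B_O=H^0(\mathcal E\otimes_R\mathcal O(O))$ are perverse microsheaves. By Proposition 6.3.1, this algebra is finite over the graded field $\mathcal O(O)$. So each module has a finite filtration with semisimple quotients. A simple module is constructible, and is supported on finitely many $\mathbb X_y$-orbits of components.

**7.1.1. Lemma.** *For simple graded $\mathcal B_O$-modules $\mathcal S$ and $\mathcal S'$, we have*
$$\mathrm{Ext}^i_{\mathcal A}(\mathcal S',\mathcal S)\cong\mathrm{Ext}_{\mathcal A}^{2\delta-k-i}(\mathcal S,\mathcal S')^*.$$

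*Proof.* The elements of $\mathcal O(O)$ give isomorphisms $L_\lambda\otimes\mathcal S\cong\mathcal S$ for $\lambda\in\mathbb X_y$, and likewise for $\mathcal S'$. By Proposition 5.2.1, the shifted perverse sheaf $\mathcal H=\mu hom(\mathcal S',\mathcal S)$ is therefore $\mathbb X_y$-equivariant.

The action on its support is free, proper and cocompact. So $\Gamma_c(\mathcal H)$ is a perfect complex over $\Bbbk'[\mathbb X_y]$, and
$$\Gamma(\mathcal H)=\Gamma_c(\mathcal H)\otimes_{\Bbbk'[\mathbb X_y]}\mathrm{Fun}(\mathbb X_y,\Bbbk').\tag{7.1}$$

The group acts trivially on $H^*(\mathcal H)=\mathrm{Ext}^*(\mathcal S',\mathcal S)$, because elements of $R$ act by natural transformations. This space is dual to the compactly supported cohomology of the Verdier dual of $\mathcal H$, which is finitely generated over $\Bbbk'[\mathbb X_y]$. Hence it is finite-dimensional.

The same holds with $\mathcal S$ and $\mathcal S'$ exchanged. By (M3), $H^*_c(\mathcal H)$ is then finite-dimensional. For a finite-dimensional module, the tensor product in (7.1) is a shift by $k$, by Poincaré duality for $\mathbb Z^k$. So $H^i(\mathcal H)\cong H_c^{i+k}(\mathcal H)$, and (M3) gives the result. ∎

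### 7.2. Flatness

**7.2.1. Proposition.** *The complex $\mathcal E$ is a vector bundle on $Y$, placed in degree zero.*

*Proof.* Keep the notation of §7.1, and put $\mathcal F=\mathcal O(O)\otimes\mathcal W$. This object is bounded by Corollary 6.2.2(2). Suppose that it is nonzero. Let $-e\le0$ be its lowest degree, and choose a simple submodule $\mathcal S\subset H^{-e}\mathcal F$.

Put $n=2\delta-k$. By Lemma 7.1.1, the functors $\mathrm{Ext}^{>n}(-,\mathcal S)$ vanish on graded $\mathcal B_O$-modules, and $\mathrm{Ext}^n(\mathcal S,\mathcal S)\ne0$. We therefore have surjections
$$\mathrm{Ext}^{n+e}(\mathcal F,\mathcal S)\twoheadrightarrow\mathrm{Ext}^n(H^{-e}\mathcal F,\mathcal S)\twoheadrightarrow\mathrm{Ext}^n(\mathcal S,\mathcal S)\neq0.$$

On the other hand, $\mathrm{Hom}_{\mathcal A}(\mathcal F,\mathcal S)=\mathrm{Hom}_Y(\mathcal O(O),\Phi\mathcal S)$. This complex lies in degrees $\le n$, because $O$ is smooth of codimension $n$. Hence $e=0$.

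So the derived fiber of $\mathcal E$ at every prime of $R$ lies in degree zero. As $R$ is Noetherian, $\mathcal E$ is a flat module in degree zero. It is finitely generated by Proposition 6.3.1. ∎

### 7.3. Multiplicity one

**7.3.1. Proposition.** *The vector bundle $\mathcal E$ has rank one.*

*Proof.* Let $P=\sum m_\nu e^\nu\in\mathbb Z[\mathbb X]$ be the character of the fiber $\mathcal E_{y_0}$. Since $Y$ is connected and $\mathcal E\neq0$, the rank of $\mathcal E$ is $P(1)>0$. There are no morphisms between different components of $\mathrm{Bun}$, so $P$ is supported on the coroot lattice $\mathbb X_0$.

Let $\mathcal F=\Bbbk_{y_0}\otimes\mathcal W$. It is a perverse microsheaf with compact support and characteristic cycle $\sum m_\nu[C_\nu]$. We compute
$$\sum_\nu\chi\,\mathrm{Hom}(L_\nu\otimes\mathcal F,\mathcal F)\,e^\nu$$
in two ways.

By the Koszul resolution of $\Bbbk_{y_0}$, it equals $P\prod_\alpha(1-e^\alpha)^{d-1}$, where $\alpha$ runs over the coroots.

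By (M4) and translation invariance of intersection numbers, it equals $\pm P\,\overline P\,\beta$, where
$$\overline P=\sum m_\nu e^{-\nu},\qquad\beta=\sum_\nu([C_\nu]\cdot[C_0])\,e^\nu\in\mathbb Z[\mathbb X_0].$$

Hence $\overline P$ divides $\prod_\alpha(1-e^\alpha)^{d-1}$ in the unique factorization domain $\mathbb Z[\mathbb X_0]$. Each coroot is primitive in $\mathbb X_0$, so each $1-e^\alpha$ is prime. None of these primes divides $\overline P$, since $\overline P(1)\ne0$. So $P$ is a unit, and $P(1)=1$. ∎

**7.3.2. Proof of Theorem 1.1.3.** By Propositions 7.2.1 and 7.3.1, the unit $R\to\mathcal E$ is an isomorphism. By (5.3), $\Phi$ is a $\mathrm{QCoh}(Y)$-linear equivalence. Property (1) was shown in §5.3. Property (2) follows from Proposition 5.2.1. ∎

**7.3.3. Proof of Corollary 1.2.1.** For a point $y:\operatorname{Spec}\Bbbk\to Y$, the sheaf $y_*\Bbbk$ has every graded piece one-dimensional. The projection formula shows that it is an eigenobject for tensoring with the $\sigma_V$. The fiber of $\mathrm{QCoh}(Y)$ at $y$ is the category of complexes of vector spaces. This proves (1).

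Part (2) holds because $Y$ is the quotient of a smooth affine variety by a torus.

For (3), the objects in question correspond to complexes of graded $R$-modules with finite-dimensional total cohomology. These are the coherent complexes supported on the fixed locus of $T^\vee$, which is $\{y_0\}$. The simple ones are the modules $L_\nu\otimes\Bbbk_{y_0}$. ∎

## References

[AGKRRV] D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support. arXiv:2010.01906.

[BBMY1] R. Bezrukavnikov, P. Boixeda Alvarez, M. McBreen, Z. Yun, Non-abelian Hodge moduli spaces and homogeneous affine Springer fibers. Pure Appl. Math. Q. 21 (2025), 61–130.

[BBMY2] R. Bezrukavnikov, P. Boixeda Alvarez, M. McBreen, Z. Yun, Affine Springer fiber and the small quantum group. arXiv:2604.11966.

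[BK] R. Bezrukavnikov, M. Kapranov, Microlocal sheaves and quiver varieties. Ann. Fac. Sci. Toulouse 25 (2016).

[Bo] P. Boalch, Geometry and braiding of Stokes data; fission and wild character varieties. Ann. of Math. 179 (2014).

[Br] T. Braden, Hyperbolic localization of intersection cohomology. Transform. Groups 8 (2003).

[CKNS] L. Côté, C. Kuo, D. Nadler, V. Shende, Perverse microsheaves. arXiv:2209.12998.

[DK] A. D'Agnolo, M. Kashiwara, Riemann–Hilbert correspondence for holonomic D-modules. Publ. Math. IHÉS 123 (2016).

[EM] S. Evens, I. Mirković, Characteristic cycles for the loop Grassmannian and nilpotent orbits. Duke Math. J. 97 (1999).

[FGV] E. Frenkel, D. Gaitsgory, K. Vilonen, On the geometric Langlands conjecture. J. Amer. Math. Soc. 15 (2002).

[Ga] D. Gaitsgory, On a vanishing conjecture appearing in the geometric Langlands correspondence. Ann. of Math. 160 (2004).

[Gi] V. Ginsburg, Characteristic varieties and vanishing cycles. Invent. Math. 84 (1986), 327–402.

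[GR] D. Gaitsgory, S. Raskin, Proof of the geometric Langlands conjecture V: the multiplicity one theorem. arXiv:2409.09856.

[GS] S. Guillermou, P. Schapira, Microlocal theory of sheaves and Tamarkin's non displaceability theorem. arXiv:1106.1576.

[HS] M. Hu, V. Shende, Sinks and mirrors. arXiv:2611.11660.

[Iw] I. Iwanari, Tannaka duality and stable infinity-categories. J. Topol. 11 (2018).

[JY] X. Jin, Z. Yun, Mirror symmetry of the affine Toda systems. arXiv:2605.21159.

[KS] M. Kashiwara, P. Schapira, *Sheaves on manifolds*. Springer, 1990.

[MV] I. Mirković, K. Vilonen, Geometric Langlands duality and representations of algebraic groups over commutative rings. Ann. of Math. 166 (2007).

[Ngô] B. C. Ngô, Le lemme fondamental pour les algèbres de Lie. Publ. Math. IHÉS 111 (2010).

[NS] D. Nadler, V. Shende, Invariance of microsheaves on stable Higgs bundles. arXiv:2301.01342.

[NT] D. Nadler, J. Taylor, The Whittaker functional is a shifted microstalk. arXiv:2206.09216.

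[NY] D. Nadler, Z. Yun, Spectral action in Betti geometric Langlands. Israel J. Math. 232 (2019).

[Ta] D. Tamarkin, Microlocal condition for non-displaceability. arXiv:0809.1584.
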